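\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbf E}}
\newcommand{\bbP}{{\mathbf P}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}

\numberwithin{equation}{section}
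\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{assumption}[theorem]{\bf Assumption}

\begin{document}

\title[A metal--insulator transition for sums of projections]{A metal--insulator transition for sums of projections with random coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\{\psi_n\}_{n\in\bbZ}$ be unit vectors with a bounded shift invariant Gram matrix, and let $\varkappa_n$ be positive i.i.d.\ random variables. Pastur and Pushnitski showed that
\[
\calP_\varkappa=\sum_{n\in\bbZ}\varkappa_n\jap{\cdot,\psi_n}\psi_n
\]
has pure point spectrum when the vectors are nearly orthogonal. We prove that this one-dimensional model also has a metallic phase. We give explicit Gram matrices $1+\alpha L$, where $L$ has summable rows, such that for a class of distributions including the uniform one, the spectrum is almost surely pure point for small $\alpha$ and purely absolutely continuous on an interval for larger $\alpha$. The two spectral types can coexist in one operator. Near-orthogonality in the $\ell^p$ sense forces localisation for every $p<1$, but for no $p>1$. The same transition occurs in the Anderson model on $\bbZ$ with a bounded i.i.d.\ potential and non-random, translation invariant, summable hopping.
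\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $\{\psi_n\}_{n\in\bbZ}$ be unit vectors spanning a Hilbert space. Suppose that $\jap{\psi_n,\psi_m}=\widehat\varphi_{n-m}$ are the Fourier coefficients of a bounded function $\varphi\geq0$ on the circle $\bbT$, called the \emph{symbol}. Every such function with mean one arises in this way. Pastur and Pushnitski \cite{PP} introduced the ergodic operator
\begin{equation}
\boxed{\calP_\varkappa=\sum_{n=-\infty}^\infty\varkappa_n\jap{\cdot,\psi_n}\psi_n}
\label{eq:model}
\end{equation}
where the $\varkappa_n$ are independent, with a common distribution $\bbP_0$ of compact support in $(0,\infty)$. They located its spectrum and studied its density of states. They also proved \cite[Theorem~2.9]{PP} that the spectrum is almost surely pure point if $\bbP_0$ is H\"older continuous and $\sum_{n\neq0}\abs{\widehat\varphi_n}^p$ is small for a suitable $p<1$.

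This leaves open whether anything other than localisation can happen for a regular distribution $\bbP_0$. The index set is one-dimensional and the coefficients are independent, so experience with the Anderson model suggests that it cannot. We show that it can. Our hypothesis on the randomness is the following.

\begin{assumption}\label{ass:P}
\begin{enumerate}[\rm (a)]
\item $\bbP_0$ has a bounded density $\rho$ with compact support in $(0,\infty)$.
\item $I$ is a compact interval, and $\rho$ is positive and real-analytic in a neighbourhood of $I$.
\end{enumerate}
\end{assumption}

For instance, $\bbP_0$ may be uniform, and $I$ may be any compact interval in the interior of its support. We prove:
\begin{itemize}
\item A transition from pure point to purely absolutely continuous (a.c.) spectrum on $I$ along an explicit family of symbols $\varphi=1+\alpha\phi$ with summable Fourier coefficients.
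\item Coexistence of the two spectral types within a single band.
\item That $p=1$ is the exact threshold for localisation of nearly orthogonal vectors in the $\ell^p$ scale.
\item The same transition for the Anderson model on $\bbZ$ with long-range hopping.
\end{itemize}

\subsection{Discussion}
\emph{The mechanism.} Our symbols are built from widely separated frequencies $N_l$. Hopping over the distance $N_l$ couples the system formed by the earlier frequencies to nearly independent copies of itself. Seen from one copy, the others act as a damping. We replace an artificial damping by true hopping, one frequency at a time, and show that the variance of the matrix elements of the resolvent stays bounded. When the hopping is summable, the damping at each step is smaller than the new hopping amplitude, so the Neumann series is not available. The main tool for overcoming this is Lemma~\ref{lma:av}. It shows that the \emph{averaged} resolvent is Lipschitz in the hopping operator with respect to the \emph{operator norm}, uniformly up to the real axis.

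\emph{What is not proved.} We exhibit both phases, but do not show that a single critical coupling or a single energy separates them. Our hopping is summable but lacunary, and decays very slowly with distance. We prove nothing about a.c.\ spectrum for power-law hopping, or for distributions without a locally analytic density.

\emph{Related literature.} For long-range operators on $\bbZ$ with non-random hopping and i.i.d.\ disorder, the rigorous results known to us point towards localisation. At strong disorder it follows from the method of Aizenman and Molchanov \cite{AM}; see \cite{JS2} for a recent sharpening. At arbitrary disorder, Jiang and Shi \cite{JS1}, building on \cite{JM}, prove it for the hopping $\abs{n}^{-r}$, $r>3/2$, with a uniform potential. Ammari and Qiu \cite{AQ} exclude a.c.\ spectrum for a class of Laurent operators with multiplicative disorder. In physics, resonance counting \cite{Lev} identifies summability of the hopping as the borderline for localisation at strong disorder, and a transition at the band edge has been discussed for $1<r<3/2$ \cite{dM}.

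Absolutely continuous spectrum is known on trees \cite{Klein,AW,AL} and antitrees \cite{Sadel}. A recent preprint \cite{OAI} gives a proof on $\bbZ^d$, $d\geq3$, at weak disorder. We use none of these theorems. To our knowledge, Theorems~\ref{thm:main} and \ref{thm:And} are the first proofs of extended states for operators on $\bbZ$ with bounded i.i.d.\ disorder and a bounded, non-random, translation invariant kinetic term.

Several ingredients have predecessors. An artificial damping is traded for randomness scale by scale in \cite{vSW} and in \cite{OAI}. Single-site moments are bounded by contour deformation in \cite{CFS,KKN}; there the bounds are summed over paths, which requires the hopping to be small in $\ell^1$. Writing a disorder average as a vacuum expectation in a tensor product is the augmented space idea \cite{Mook}; Lemma~\ref{lma:av} uses a non-self-adjoint version of it. The bounded Riesz products in \eqref{eq:phi} are classical \cite[Chapter~V]{Zyg}.

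\subsection{The structure of the paper}
Section~\ref{sec:main} describes the symbols and states the results. Section~\ref{sec:av} concerns averaged resolvents. Section~\ref{sec:step} treats the addition of one frequency, and Section~\ref{sec:iter} iterates this step. Absolute continuity is deduced in Section~\ref{sec:ac}, and the remaining statements are proved in Section~\ref{sec:pp}. Two standard spectral criteria are recalled in the Appendix.

\subsection{Notation}
Inner products are linear in the first argument, and $\{\delta_n\}$ is the standard basis of $\ell^2(\bbZ)$. For a bounded function $\zeta$ on $\bbT$ or $\bbT^2$, we write $L_\zeta$ for the Laurent operator with matrix $\widehat\zeta_{x-y}$ on $\ell^2(\bbZ)$ or $\ell^2(\bbZ^2)$; its norm is $\norm{\zeta}_\infty$. For an operator $X$ we put $\Im X=(X-X^*)/2\ii$. Expectation is denoted by $\bbE$, and $\Var g=\bbE\abs{g-\bbE g}^2$. For a random scalar or vector $u$, we put $\norm{u}_{L^n}=(\bbE\norm{u}^n)^{1/n}$.

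\section{Main results}\label{sec:main}

\subsection{The symbols}
Fix an integer $N\geq2$ and put $N_l=N^{3^l}$ for $l\geq0$. Split $\{1,2,\dots\}$ into consecutive blocks $B_1,B_2,\dots$ of lengths $M_1,M_2,\dots$. Choose a summable sequence $T_j>0$ and numbers $0<a_j\leq M_j^{-1/2}$, and define
\begin{equation}
\phi(k)=\sum_{j=1}^\infty T_j\Im\prod_{l\in B_j}\bigl(1+\ii a_j\cos N_lk\bigr).
\label{eq:phi}
\end{equation}
Each product has modulus at most $\sqrt\ee<2$, and the frequencies in its expansion are distinct. Hence $\phi$ is real, even and continuous, with $\widehat\phi_0=0$ and $\norm{\phi}_\infty\leq2\sum_jT_j$.

Our main example, denoted by $\Phi_M$, depends on one integer $M\geq2$ and corresponds to
\begin{equation}
N=M,\qquad T_j=j^{-6/5},\qquad
M_j=\begin{cases}M,&j\leq M,\\ 1,&j>M,\end{cases}\qquad a_j=M_j^{-1/2}.
\label{eq:PhiM}
\end{equation}
Thus $\Phi_M$ is a trigonometric polynomial plus the lacunary series
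\[
\sum_{j>M}j^{-6/5}\cos N_{M^2-M+j}k .
\]
We have $\norm{\Phi_M}_\infty<12$, and the Fourier coefficients of $\Phi_M$ belong to $\ell^p$ for all $p>5/6$.

\subsection{The transition}
\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:P}, there exists $\alpha_2\in(0,1/24]$ with the following property. For any $\alpha_1\in(0,\alpha_2)$ and all sufficiently large $M$, there exists $\alpha_0\in(0,\alpha_1)$ such that for the symbol $\varphi=1+\alpha\Phi_M$:
\begin{enumerate}[\rm (i)]
\item If $0<\alpha<\alpha_0$, then almost surely $\calP_\varkappa$ has pure point spectrum.
\item If $\alpha_1\leq\alpha\leq\alpha_2$, then almost surely $I\subset\sigma(\calP_\varkappa)$ and the spectrum of $\calP_\varkappa$ in $I$ is purely absolutely continuous.
\end{enumerate}
\end{theorem}

The proof shows that $M\geq C\alpha_1^{-30}$ is enough, with $C$ depending on $\bbP_0$ and $I$. Part (ii) is proved in Section~\ref{sec:ac} and part (i) in Section~\ref{sec:pp}.

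\subsection{Coexistence}
The spectral type can also change with the energy. In the next theorem, states are extended where the density of $\bbP_0$ is high and localised where it is low.

\begin{theorem}\label{thm:co}
There exist $\alpha>0$, $M\geq2$ and $w_0>0$ such that the following holds for $0<w<w_0$. Let $\bbP_0$ be the average of the uniform distributions on $[1,2]$ and on $[1,1+w]$, and let $\varphi=1+w\alpha\Phi_M$. Then almost surely the spectrum of $\calP_\varkappa$ is an interval containing $[1,2]$. It is purely absolutely continuous in $(1+w/3,1+2w/3)$ and pure point in $[3/2,\infty)$.
\end{theorem}

The proof is in Section~\ref{sec:pp}.

\subsection{The threshold for nearly orthogonal vectors}
Suppose that $\widehat\phi\in\ell^p$ with $p<1$. Then under Assumption~\ref{ass:P}(a), the symbol $1+\alpha\phi$ gives pure point spectrum for all small $\alpha$; see Proposition~\ref{prp:loc}. This fails for every $p>1$.

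\begin{theorem}\label{thm:lp}
For every $p>1$ there is a function $\phi$ of the form \eqref{eq:phi}, with $\widehat\phi\in\ell^p$, which has the following property. Under Assumption~\ref{ass:P}, for $\varphi=1+\alpha\phi$ and every sufficiently small $\alpha>0$, almost surely $I\subset\sigma(\calP_\varkappa)$ and the spectrum of $\calP_\varkappa$ in $I$ is purely absolutely continuous.
\end{theorem}

Here a single function $\phi$ serves all admissible distributions, and extended states persist however close the vectors are to being orthogonal. The proof is in Section~\ref{sec:ac}.

\subsection{The Anderson model}
\begin{theorem}\label{thm:And}
Let $V=\{V_n\}_{n\in\bbZ}$ be i.i.d.\ with a bounded compactly supported density, which is positive and real-analytic near a compact interval $I$. Then the conclusions of Theorems~\ref{thm:main} and \ref{thm:lp} hold with $\calP_\varkappa$ replaced by the operators $V+\alpha L_{\Phi_M}$ and $V+\alpha L_\phi$ on $\ell^2(\bbZ)$, respectively.
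\end{theorem}

The proof is in Section~\ref{sec:pp}.

\section{Averaged resolvents}\label{sec:av}

\subsection{Reduction to a dissipative problem}
Let $\varphi=1+\phi\geq1/2$. By \cite[Section~3]{PP}, we may take $\psi_n=L_{\sqrt\varphi}\delta_n$ in $\ell^2(\bbZ)$. Then $\calP_\varkappa=L_{\sqrt\varphi}\varkappa L_{\sqrt\varphi}$, and this operator is unitarily equivalent to $\calQ_\varkappa=\sqrt\varkappa L_\varphi\sqrt\varkappa$. For $\Im z>0$,
\begin{equation}
(\calQ_\varkappa-z)^{-1}=\varkappa^{-1/2}(D+L_\phi)^{-1}\varkappa^{-1/2},\qquad D=1-z/\varkappa .
\label{eq:red}
\end{equation}
Until the end of Section~\ref{sec:iter} we use only the following properties of $D$.

\begin{assumption}\label{ass:D}
$D$ is a diagonal operator whose entries are independent copies of a bounded complex random variable $d$. For some $\eta>0$ and $K\geq1$ we have $\Im d\leq-\eta$ and
\[
\abs{\bbE d^{-n}}\leq K^n\quad(n\geq1),\qquad \Im\bbE d^{-1}\geq1/K .
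\]
\end{assumption}

In Sections~\ref{sec:av}--\ref{sec:iter} all constants, including those implicit in $O(\cdot)$, \emph{depend only on $K$}. In particular, they do not depend on $\eta$.

If $X$ is bounded and $\Im X\leq-\gamma<0$, then $G=X^{-1}$ exists and
\begin{equation}
\norm{G}\leq1/\gamma,\qquad
\gamma\norm{Gb}^2\leq\Im\jap{Gb,b},\qquad
\gamma\norm{G^*b}^2\leq\Im\jap{Gb,b}.
\label{eq:ward}
\end{equation}
Any Schur complement $S$ of $X$ again satisfies $\Im S\leq-\gamma$. Indeed, $\jap{Su,u}=\jap{Xu',u'}$ for a suitable extension $u'$ of $u$.

\subsection{A bound in operator norm}
Put $r=1/(24K)$.

\begin{lemma}\label{lma:av}
Let $D$ act on $\ell^2(\Lambda)$, where $\Lambda$ is countable. For a non-random operator $Z$ with $\Im Z\leq0$ and $\norm{Z}\leq r$, put $\calF(Z)=\bbE(D+Z)^{-1}$. Then
\begin{equation}
\calF(Z)=\sum_{n\geq0}(-1)^n\bbE\bigl\{D^{-1}(ZD^{-1})^n\bigr\},
\label{eq:series}
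\end{equation}
and the $n$-th term has norm at most $12K2^{-n}$. For any two such operators,
\begin{equation}
\norm{\calF(Z)}\leq C,\qquad \norm{\calF(Z)-\calF(Z')}\leq C\norm{Z-Z'} .
\label{eq:lip}
\end{equation}
\end{lemma}

\begin{proof}
We first prove that for arbitrary non-random bounded operators $Z_1,\dots,Z_n$,
\begin{equation}
\bigl\lVert\bbE\{D^{-1}Z_1D^{-1}\cdots Z_nD^{-1}\}\bigr\rVert\leq(12K)^{n+1}\norm{Z_1}\cdots\norm{Z_n}.
\label{eq:multi}
\end{equation}
For a polynomial $P(y)=\sum P_ny^n$, put
\[
\calE P=\bbE P(d^{-1}),\qquad \norm{P}_0^2=\sum\abs{P_n}^2(2K)^{2n}.
\]
Then $\abs{\calE P}\leq2\norm{P}_0$ and $\norm{yP}_0=2K\norm{P}_0$. Define a second Hilbert norm by
\[
\norm{P}^2=\abs{\calE P}^2+\norm{P-\calE P}_0^2 ,
\]
and let $\calK$ be the completion. We have $\norm{P}_0/\sqrt2\leq\norm{P}\leq4\norm{P}_0$. So multiplication by $y$ extends to an operator $Y$ on $\calK$ with $\norm{Y}\leq12K$. The purpose of the second norm is that the constant polynomial $1$ is a \emph{unit} vector and $\jap{P,1}=\calE P$. Thus $\jap{Y^n1,1}=\bbE d^{-n}$ for all $n\geq0$.

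Suppose that $\Lambda$ is finite. Let $\Omega=\bigotimes_{x\in\Lambda}1\in\calK^{\otimes\Lambda}$, and let $Y_x$ act as $Y$ in the factor $x$. By independence,
\[
\bbE\{d_{x_0}^{-1}\cdots d_{x_n}^{-1}\}=\jap{Y_{x_0}\cdots Y_{x_n}\Omega,\Omega},\qquad x_0,\dots,x_n\in\Lambda .
\]
The operator $\mathbf Y=\bigoplus_xY_x$ on $\ell^2(\Lambda)\otimes\calK^{\otimes\Lambda}$ has norm at most $12K$. Comparing matrix elements, we see that the expectation in \eqref{eq:multi} is the compression of $\mathbf Y(Z_1\otimes1)\mathbf Y\cdots(Z_n\otimes1)\mathbf Y$ to $\ell^2(\Lambda)\otimes\Omega$. This proves \eqref{eq:multi} for finite $\Lambda$. In general, compress the $Z_i$ to finite subsets and take strong limits, using $\norm{D^{-1}}\leq1/\eta$ and dominated convergence.

Since $\Im(D+tZ)\leq-\eta$ for $t\in[0,1]$, the function $t\mapsto\bbE(D+tZ)^{-1}$ is holomorphic in a complex neighbourhood of $[0,1]$. By \eqref{eq:multi}, its Taylor series at $0$ converges for $\abs{t}<2$. Setting $t=1$ gives \eqref{eq:series}. The bounds \eqref{eq:lip} follow from \eqref{eq:multi} by telescoping each term.
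\end{proof}

If $\Im\zeta\leq0$ and $\norm{\zeta}_\infty\leq r$, then $\calF(L_\zeta)$ commutes with shifts. We denote its symbol by $\mu[\zeta]$. Note that $\mu[0]=\bbE d^{-1}$.

\subsection{The variance of the resolvent}
For $\gamma>0$, call a function $\zeta$ on $\bbT$ or $\bbT^2$ \emph{$\gamma$-admissible} if
\[
\norm{\zeta}_\infty\leq r/2,\qquad \Im\zeta\leq-\gamma .
\]
This forces $\gamma<1$. For such $\zeta$, put $G_\zeta=(D+L_\zeta)^{-1}$ and
\[
\calV(\zeta)=\max\Bigl\{1,\ \sup_{\norm{b}=1}\Var\jap{G_\zeta b,b}\Bigr\}.
\]
By \eqref{eq:lip}, polarisation and \eqref{eq:ward}, for non-random vectors $a$ and $b$ we have
\begin{gather}
\norm{\jap{G_\zeta a,b}}_{L^2}\leq C\calV(\zeta)^{1/2}\norm{a}\norm{b},
\label{eq:V1}\\
\norm{G_\zeta b}_{L^2}^2\leq C\gamma^{-1}\norm{b}^2,\qquad
\norm{G_\zeta b}_{L^4}^2\leq C\gamma^{-1}\calV(\zeta)^{1/2}\norm{b}^2 .
\label{eq:V2}
\end{gather}
The same bounds hold for $G_\zeta^*$. By conditioning, they apply also to random vectors independent of $G_\zeta$. The first bound in \eqref{eq:V2} gives
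\begin{equation}
\calV(\zeta)\leq C/\gamma .
\label{eq:triv}
\end{equation}

\begin{lemma}\label{lma:har}
Let $\zeta$ and $\zeta'$ be $\gamma$-admissible, and let $\norm{\zeta-\zeta'}_\infty\leq h\gamma$ with $h\leq1$. Then
\begin{equation}
\abs{\jap{(G_{\zeta'}-G_\zeta)b,b}}\leq2h\Im\jap{G_\zeta b,b}
\label{eq:har}
\end{equation}
and $\calV(\zeta')\leq\ee^{Ch}\calV(\zeta)$.
\end{lemma}

\begin{proof}
The resolvent identity gives $\norm{G_{\zeta'}^*b}\leq2\norm{G_\zeta^*b}$, and it bounds the left-hand side of \eqref{eq:har} by $h\gamma\norm{G_\zeta b}\norm{G_{\zeta'}^*b}$. Now \eqref{eq:har} follows from \eqref{eq:ward}. The last claim follows from \eqref{eq:har} and \eqref{eq:V1}.
\end{proof}

\section{Adding one frequency}\label{sec:step}

\subsection{A large frequency acts as a new direction}
\begin{lemma}\label{lma:lift}
Let $\xi(k,t)=\sum\widehat\xi_{n,m}\ee^{\ii(nk+mt)}$ be $\gamma$-admissible. Assume that the series converges absolutely and that $\sum\abs{n}\abs{\widehat\xi_{n,m}}\leq Q$, where $Q>0$. For a positive integer $N$, put $\xi_N(k)=\xi(k,Nk)$. Then
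\[
\calV(\xi_N)\leq\calV(\xi)\exp\bigl(C\gamma^{-2}(Q/N)^{1/3}\bigr).
\]
\end{lemma}

\begin{proof}
Fix a unit vector $b\in\ell^2(\bbZ)$ and put $\ell=Q^{2/3}N^{1/3}$. For an interval $A\subset\bbZ$ of $N$ points, let $\chi(x)=\min\{1,\dist(x,\bbZ\setminus A)/\ell\}$. Define a contraction $J:\ell^2(\bbZ)\to\ell^2(\bbZ^2)$ by
\[
(Jf)(x_1,x_2)=\chi(x_1)f(x_1+Nx_2).
\]
Then $J^*J$ is multiplication by the $N$-periodic extension of $\chi^2|_A$. At most $2\ell$ points of $A$ have $\chi<1$. Averaging over the $N$ positions of $A$ modulo $N$, we can therefore choose $A$ so that $\norm{(1-J^*J)b}^2\leq2\ell/N$.

Couple the diagonal operators on the two lattices by taking $d_{(x_1,x_2)}=d_{x_1+Nx_2}$ for $x_1\in A$, and independent entries for $x_1\notin A$. Both have the required law, and $DJ=JD$. Next,
\[
\bigl((L_\xi J-JL_{\xi_N})f\bigr)(x_1,x_2)
=\sum_{n,m}\widehat\xi_{n,m}\bigl(\chi(x_1-n)-\chi(x_1)\bigr)f(x_1+Nx_2-n-Nm).
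\]
The difference of the values of $\chi$ is at most $\abs{n}/\ell$. For fixed $n$, it is non-zero for at most two values of $x_1$ in each residue class modulo $N$. Hence $\norm{L_\xi J-JL_{\xi_N}}\leq2Q/\ell$, and so $\norm{G_\xi J-JG_{\xi_N}}\leq2Q/(\ell\gamma^2)$. It follows that
\[
\abs{\jap{G_\xi Jb,Jb}-\jap{G_{\xi_N}b,b}}\leq\frac{2Q}{\ell\gamma^2}+\frac1\gamma\sqrt{\frac{2\ell}{N}}\leq C\gamma^{-2}(Q/N)^{1/3}.
\]
Since $\norm{Jb}\leq1$ and $\calV(\xi)\geq1$, this proves the lemma.
\end{proof}

\subsection{A new direction acts as a damping}
The next lemma is the core of the paper. It does not require the coupling $\eps$ to be smaller than the damping $\gamma$.

\begin{lemma}\label{lma:step}
There is $c_0>0$ such that the following holds. Let
\[
\xi(k,t)=\zeta(k)+\sum_{n\neq0}w_n(k)\ee^{\ii nt}
\]
and $\zeta'(k)$ be $\gamma$-admissible, and suppose that
\begin{equation}
\sum_{n\neq0}\norm{w_n}_\infty\leq\eps,\qquad
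\Bigl\lVert\zeta-\zeta'-\mu[\zeta]\sum_{n\neq0}w_nw_{-n}\Bigr\rVert_\infty\leq h\gamma .
\label{eq:hyp}
\end{equation}
Put $q=\eps^2/\gamma$. If $h\leq c_0$ and $q\leq c_0$, then
\[
\calV(\xi)\leq\calV(\zeta')\Bigl(1+C(h+\eps^2)+C(1+\eps/\gamma)^4q^2\,\calV(\zeta')\Bigr).
\]
\end{lemma}

\begin{proof}
Write $\ell^2(\bbZ^2)=\bigoplus_{n\in\bbZ}\ell^2(\bbZ)$, where $n$ is dual to $t$, and call the summands \emph{layers}. Then $D=\bigoplus D_n$ with independent $D_n$, and $L_\xi=\bigoplus L_\zeta+W$. Here $W$ has the blocks $W_{n-m}=L_{w_{n-m}}$, with $W_0=0$, and $\norm{W}\leq\eps$. The function $\zeta$ is $\gamma$-admissible, being an average of $\xi$. Put
\begin{gather*}
\calV=\calV(\zeta'),\qquad \Sigma=L_{\zeta-\zeta'},\\
R_n=(D_n+L_\zeta)^{-1},\qquad R_n'=(D_n+L_{\zeta'})^{-1},\qquad R=\bigoplus R_n .
\end{gather*}
By \eqref{eq:hyp}, $\norm{\Sigma}\leq(h+Cq)\gamma\leq\gamma$ if $c_0$ is small. So $\calV(\zeta)\leq C\calV$ by Lemma~\ref{lma:har}.

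Fix a unit vector $b=\bigoplus b_n$ and put
\[
g=\jap{G_\xi b,b},\qquad f_n=\jap{R_n'b_n,b_n},\qquad f=\sum_nf_n,\qquad \Gamma_n=\Im\jap{R_nb_n,b_n}.
\]
By \eqref{eq:V1}, $\norm{\Gamma_n}_{L^2}\leq C\calV^{1/2}\norm{b_n}^2$. The $f_n$ are independent, so
\begin{equation}
\Var f\leq\calV(1-\Delta),\qquad
\Delta:=1-\sum_n\norm{b_n}^4=\sum_n\norm{b_n}^2\bigl(1-\norm{b_n}^2\bigr).
\label{eq:varf}
\end{equation}
The gain $\Delta$ will absorb the terms of first order in $W$.

\smallskip
\emph{Step 1: the size of $g-f$.} We have
\begin{equation}
G_\xi=R-RWR+RWG_\xi WR .
\label{eq:exp}
\end{equation}
Accordingly $g=g_0-g_1+g_2$, where
\[
g_0=\jap{Rb,b},\qquad g_1=\jap{RWRb,b},\qquad g_2=\jap{G_\xi u,\widetilde u},
\]
with $u=WRb$ and $\widetilde u=W^*R^*b$. By \eqref{eq:har}, $\norm{g_0-f}_{L^2}\leq C(h+q)\calV^{1/2}$.

The largest of the numbers $\norm{b_n}^2$ is at least $1-\Delta$. Therefore, for $m\neq0$, we have $\sum_n\norm{b_n}\norm{b_{n-m}}\leq2\sqrt\Delta$. For $n\neq m$ the operators $R_n$ and $R_m$ are independent, so \eqref{eq:V1} and \eqref{eq:V2} give
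\begin{align*}
\norm{g_1}_{L^2}&\leq\sum_{n\neq m}\norm{\jap{R_nW_{n-m}R_mb_m,b_n}}_{L^2}\\
&\leq C(\calV/\gamma)^{1/2}\sum_{n\neq m}\norm{W_{n-m}}\norm{b_n}\norm{b_m}\leq C(\calV q\Delta)^{1/2}.
\end{align*}

Since $W_0=0$, the components $u_n$ and $\widetilde u_n$ are independent of $D_n$. By \eqref{eq:V2} and Young's inequality for convolutions,
\[
\sum_n\bigl(\norm{u_n}_{L^4}^2+\norm{\widetilde u_n}_{L^4}^2\bigr)\leq C\calV^{1/2}q .
\]
Applying \eqref{eq:V1} and \eqref{eq:V2} in each layer, conditionally on the other layers, we obtain
\begin{gather*}
\norm{\jap{Ru,\widetilde u}}_{L^2}\leq C\calV^{1/2}\sum_n\norm{u_n}_{L^4}\norm{\widetilde u_n}_{L^4}\leq C\calV q,\\
\norm{Ru}_{L^4}^2\leq\sum_n\norm{R_nu_n}_{L^4}^2\leq C\calV q/\gamma,
\end{gather*}
and in the same way $\norm{R^*\widetilde u}_{L^4}^2\leq C\calV q/\gamma$. A second use of \eqref{eq:exp} gives
\[
\abs{g_2}\leq\abs{\jap{Ru,\widetilde u}}+(\eps+\eps^2/\gamma)\norm{Ru}\norm{R^*\widetilde u},
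\]
and so $\norm{g_2}_{L^2}\leq C(1+\eps/\gamma)^2q\calV$. Altogether,
\begin{equation}
\Var(g-f)\leq C\calV\bigl(q\Delta+h^2+(1+\eps/\gamma)^4q^2\calV\bigr).
\label{eq:vargf}
\end{equation}

\smallskip
\emph{Step 2: the covariance of $g-f$ and $f$.} Here the Cauchy--Schwarz inequality is too crude, and we use Lemma~\ref{lma:av}. Fix $n$ and split the space into the layer $n$ and its complement:
\[
L_\xi=\begin{pmatrix}L_\zeta&B\\ B'&A\end{pmatrix},\qquad
D=D_n\oplus D_\circ,\qquad b=b_n\oplus b_\circ .
\]
We have $\norm{B},\norm{B'}\leq\eps$. The operator $Z=A-B'R_nB$ depends only on $D_n$. It is a Schur complement of $L_\xi+(D_n\oplus0)$, so $\Im Z\leq-\gamma$. Also $\norm{Z-A}\leq q$, whence $\norm{Z}\leq r$ for small $c_0$. Block inversion gives
\[
g=\jap{R_nb_n,b_n}+\bigl\langle(D_\circ+Z)^{-1}(b_\circ-B'R_nb_n),\ b_\circ-B^*R_n^*b_n\bigr\rangle .
\]
Averaging over $D_\circ$ replaces $(D_\circ+Z)^{-1}$ by $\calF(Z)$, and $\norm{\calF(Z)-\calF(A)}\leq Cq$ by \eqref{eq:lip}. By \eqref{eq:ward}, both $\norm{B'R_nb_n}^2$ and $\norm{B^*R_n^*b_n}^2$ are at most $q\Gamma_n$. Thus, with the non-random operator $F=\calF(A)$,
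\begin{equation}
\begin{split}
\bbE\{g\mid D_n\}={}&\jap{(R_n+R_nBFB'R_n)b_n,b_n}+\jap{Fb_\circ,b_\circ}\\
&-\jap{R_nb_n,(FB')^*b_\circ}-\jap{R_nBFb_\circ,b_n}+O\bigl(q\norm{b_\circ}^2+q^2\Gamma_n\bigr).
\end{split}
\label{eq:cond}
\end{equation}

The second term on the right is non-random. By \eqref{eq:V1}, the third and fourth terms have $L^2$ norm at most $C\calV^{1/2}\eps\norm{b_n}\norm{b_\circ}$. Consider the first term. By \eqref{eq:lip}, $F$ differs from $\bigoplus_{m\neq n}L_{\mu[\zeta]}$ by $O(\eps)$ in norm. Hence \eqref{eq:hyp} gives $\norm{BFB'-\Sigma}\leq h\gamma+C\eps^3$. On the other hand,
\[
R_n'=R_n+R_n\Sigma R_n+R_n\Sigma R_n'\Sigma R_n .
\]
By \eqref{eq:ward}, the first term in \eqref{eq:cond} therefore differs from $f_n$ by at most
\[
C\bigl(h+\eps q+(h+q)^2\bigr)\Gamma_n\leq C(h+\eps^2+q^2)\Gamma_n .
\]
We conclude that the standard deviation of $\bbE\{g\mid D_n\}-f_n$ is at most
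\[
C\calV^{1/2}\bigl(\eps\norm{b_n}\norm{b_\circ}+q\norm{b_\circ}^2+h+\eps^2+q^2\bigr).
\]
The standard deviation of $f_n$ is at most $\calV^{1/2}\norm{b_n}^2$, and by independence
\[
\Cov(g-f,f_n)=\Cov\bigl(\bbE\{g\mid D_n\}-f_n,\ f_n\bigr).
\]
Sum over $n$, using $\norm{b_\circ}^2=1-\norm{b_n}^2$, the definition of $\Delta$ and the Cauchy--Schwarz inequality. This gives
\begin{equation}
\abs{\Cov(g-f,f)}\leq C\calV\bigl(\eps\sqrt\Delta+q\Delta+h+\eps^2+q^2\bigr).
\label{eq:cov}
\end{equation}

\smallskip
\emph{Step 3: conclusion.} Combining \eqref{eq:varf}, \eqref{eq:vargf} and \eqref{eq:cov}, we get
\[
\Var g\leq\calV\Bigl(1-\Delta+C\bigl(q\Delta+\eps\sqrt\Delta+h+\eps^2+(1+\eps/\gamma)^4q^2\calV\bigr)\Bigr).
\]
For small $c_0$ we have $Cq\Delta\leq\Delta/2$, while $C\eps\sqrt\Delta\leq\Delta/2+C^2\eps^2/2$. The dependence on $b$ disappears, and the lemma follows.
\end{proof}

\section{Iteration: a uniform bound on the resolvent}\label{sec:iter}

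\subsection{The criterion}
For a function $\phi$ of the form \eqref{eq:phi}, put
\[
\eps_j=T_ja_j,\qquad v_j=M_j\eps_j^2\leq T_j^2,\qquad s_j=\sum_{i>j}v_i\quad(j\geq0).
\]
One should think of $\eps_j$ as the amplitude of one frequency in the block $B_j$, and of $s_j$ as the damping produced by the later blocks.

\begin{theorem}\label{thm:crit}
Under Assumption~\ref{ass:D}, there is $c_1=c_1(K)>0$ such that the following holds. Suppose that $\sum_jT_j\leq c_1$, that $v_j\leq8v_{j+1}$ for all $j$, and that for some $j_0\geq0$,
\begin{gather}
\sum_{j>j_0}M_j\frac{\eps_j^4}{s_j^2}\Bigl(1+\frac{\eps_j}{s_j}\Bigr)^4\leq c_1s_{j_0},
\label{eq:crit1}\\
\sum_{j>j_0}s_j^{-2}\sum_{l\in B_j}N_{l-1}^{-1/3}\leq1 .
\label{eq:crit2}
\end{gather}
Then $\bbE\abs{\jap{(D+L_\phi)^{-1}b,b}}^2\leq C/s_{j_0}$ for all unit vectors $b\in\ell^2(\bbZ)$.
\end{theorem}

The rest of the section contains the proof. We take $c_1$ small; the constants $C$ do not depend on it. Note that $s_{j-1}\leq9s_j$.

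\subsection{The interpolating symbols}
Let $\phi_j$ be the sum of the first $j$ terms in \eqref{eq:phi}, with $\phi_0=0$, and let $\mu_j=\mu[\phi_j]$. By Lemma~\ref{lma:av} and Assumption~\ref{ass:D}, for small $c_1$,
\begin{equation}
\abs{\mu_j}\leq C,\qquad \Im\mu_j\geq\frac1{2K},\qquad \norm{\mu_j-\mu_{j-1}}_\infty\leq CT_j .
\label{eq:mu}
\end{equation}

Fix a block $B_j$ and introduce variables $t_1,\dots,t_{M_j}\in\bbT$. Write $\mathsf A_m$ for the average over $t_m$, and $\mathsf A_{>m}$ for the average over $t_{m+1},\dots,t_{M_j}$. For $0\leq m\leq M_j$, put
\[
\Pi_m=\prod_{i=1}^m(1+\ii a_j\cos t_i),\qquad
\sigma_m=\frac{\eps_j^2}2\sum_{i=m}^{M_j-1}\mathsf A_{>m}(\Re\Pi_i)^2 .
\]
These are functions of $t_1,\dots,t_m$. We have $0\leq\sigma_m\leq2v_j$, $\sigma_{M_j}=0$, and
\begin{equation}
\sigma_{m-1}-\mathsf A_m\sigma_m=\tfrac12\eps_j^2(\Re\Pi_{m-1})^2 .
\label{eq:sig}
\end{equation}
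For $i\geq m$, the function $\Re\Pi_i$ is affine in $a_j\cos t_m$, with coefficients bounded by $2$. Hence $\sigma_m-\mathsf A_m\sigma_m$ is a trigonometric polynomial in $t_m$ of degree at most two, with coefficients
\begin{equation}
O(v_ja_j)=O(T_j\eps_j).
\label{eq:osc}
\end{equation}
Since $\Re\Pi_i$ has mean one, the number $\sigma_0$ is at least $v_j/2$. Let $S_j$ be the sum of the numbers $\sigma_0$ over the blocks $B_{j+1},B_{j+2},\dots$. Then $s_j/2\leq S_j\leq2s_j$.

Consider the functions
\begin{equation}
\phi_{j-1}(k)+T_j\Im\Pi_m-(S_j+\sigma_m)\mu_{j-1}(k),\qquad 0\leq m\leq M_j .
\label{eq:interp}
\end{equation}
For all values of the variables, their modulus is at most $Cc_1\leq r/2$. By \eqref{eq:mu}, their imaginary part is at most $-\gamma_j$, where
\[
\gamma_j=s_j/(4K).
\]
Let $\zeta_{j,m}(k)$ be obtained from \eqref{eq:interp} by substituting $t_i=N_{l(i)}k$, where $l(i)$ is the $i$-th element of $B_j$. Also put $\zeta^{(j)}=\phi_j-S_j\mu_j$ for $j\geq0$. All of these are $\gamma_j$-admissible, and
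\begin{equation}
\zeta_{j,0}=\zeta^{(j-1)},\qquad \norm{\zeta_{j,M_j}-\zeta^{(j)}}_\infty\leq CT_j\gamma_j .
\label{eq:ends}
\end{equation}

\subsection{One step}
Let $j>j_0$, $1\leq m\leq M_j$ and $l=l(m)$. In \eqref{eq:interp}, substitute for $t_1,\dots,t_{m-1}$ only, and keep $t=t_m$ free. This gives a $\gamma_j$-admissible function $\xi(k,t)$ with $\xi(k,N_lk)=\zeta_{j,m}(k)$.

We first apply Lemma~\ref{lma:lift}. As functions of $k$, the terms $\phi_{j-1}$, $\Pi_m$ and $\sigma_m$ are trigonometric polynomials of degree at most $4N_{l-1}$, bounded by $C$. By \eqref{eq:series}, $\mu_{j-1}$ is a sum over $n\geq0$ of trigonometric polynomials of degree at most $2nN_{l-1}$, bounded by $C2^{-n}$. Bernstein's inequality gives $\norm{\partial_k^2\xi}_\infty\leq CN_{l-1}^2$. Since $\xi$ has degree at most two in $t$, we may take $Q=CN_{l-1}^2$. As $N_l=N_{l-1}^3$, we obtain
\begin{equation}
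\calV(\zeta_{j,m})\leq\calV(\xi)\exp\bigl(Cs_j^{-2}N_{l-1}^{-1/3}\bigr).
\label{eq:one1}
\end{equation}

Next we apply Lemma~\ref{lma:step} with $\zeta'=\zeta_{j,m-1}$. Let $\zeta$ be the average of $\xi$ over $t$. Then
\[
\xi-\zeta=\eps_j\Re\Pi_{m-1}\cos t-(\sigma_m-\mathsf A_m\sigma_m)\mu_{j-1}.
\]
By \eqref{eq:osc}, the coefficients $w_n$ of this function satisfy
\[
\sum_{n\neq0}\norm{w_n}_\infty\leq C\eps_j,\qquad
\sum_{n\neq0}w_nw_{-n}=\tfrac12\eps_j^2(\Re\Pi_{m-1})^2+O(T_j\eps_j^2).
\]
By \eqref{eq:sig} and \eqref{eq:lip}, respectively,
\[
\zeta-\zeta'=\tfrac12\eps_j^2(\Re\Pi_{m-1})^2\mu_{j-1},\qquad
\norm{\mu[\zeta]-\mu_{j-1}}_\infty\leq C(T_j+s_{j-1}).
\]
Moreover,
\[
(T_j+s_{j-1})\frac{\eps_j^2}{s_j}=\frac{(T_j+s_{j-1})v_j}{M_js_j}\leq\frac{8T_j+9v_j}{M_j}\leq\frac{CT_j}{M_j}.
\]
Thus \eqref{eq:hyp} holds with $\gamma=\gamma_j$, $\eps=C\eps_j$ and $h=CT_j/M_j$. For small $c_1$ we have $h\leq c_0$, and \eqref{eq:crit1} gives $q\leq c_0$. Since $\eps_j^2\leq T_j/M_j$, Lemma~\ref{lma:step} and \eqref{eq:one1} yield
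\begin{equation}
\calV(\zeta_{j,m})\leq\calV(\zeta_{j,m-1})\exp\bigl(x_l+y_l\calV(\zeta_{j,m-1})\bigr),
\label{eq:rec}
\end{equation}
where
\[
x_l=C\Bigl(\frac{T_j}{M_j}+s_j^{-2}N_{l-1}^{-1/3}\Bigr),\qquad
y_l=C\frac{\eps_j^4}{s_j^2}\Bigl(1+\frac{\eps_j}{s_j}\Bigr)^4 .
\]

\subsection{Proof of Theorem~\ref{thm:crit}}
Start from $\zeta^{(j_0)}$ and go through the blocks $B_j$, $j>j_0$, in order. Within a block use \eqref{eq:rec}. At the end of the block use \eqref{eq:ends} and Lemma~\ref{lma:har}, which costs a factor $\ee^{CT_j}$. By \eqref{eq:triv}, \eqref{eq:crit2} and \eqref{eq:crit1}, there is $C_1=C_1(K)$ such that
\[
\calV(\zeta^{(j_0)})\leq\frac{C_1}{s_{j_0}},\qquad
\sum_lx_l+\sum_jCT_j\leq C_1,\qquad
\sum_ly_l\leq C_1c_1s_{j_0}.
\]
Choose $c_1$ so that $C_1^2\ee^{C_1+1}c_1\leq1$. We claim that $\calV\leq C_1\ee^{C_1+1}/s_{j_0}$ at every stage. Indeed, as long as this holds at the earlier stages, the terms $y_l\calV$ add up to at most $1$, and so it holds at the next stage.

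By \eqref{eq:V1}, we now have $\bbE\abs{\jap{G_{\zeta^{(j)}}b,b}}^2\leq C/s_{j_0}$ for all $j\geq j_0$. Finally, $\zeta^{(j)}\to\phi$ uniformly, and all the resolvents are bounded by $1/\eta$. Hence $G_{\zeta^{(j)}}\to(D+L_\phi)^{-1}$ in norm, uniformly in the randomness. The theorem follows. \qed

\section{Absolute continuity: proofs of Theorems~\ref{thm:main}(ii) and \ref{thm:lp}}\label{sec:ac}

\subsection{From the criterion to the spectrum}\label{sec:ac1}
Enlarging $I$ slightly, we see that it suffices to prove absolute continuity in the interior of $I$.

\begin{lemma}\label{lma:ver}
Under Assumption~\ref{ass:P}, there are $K$ and $\eta_0>0$ such that $d=1-z/\varkappa_0$ satisfies Assumption~\ref{ass:D} with this $K$ whenever $\Re z\in I$ and $0<\Im z\leq\eta_0$.
\end{lemma}

\begin{proof}
Clearly $d$ is bounded and $\Im d\leq-\Im z/\max\supp\bbP_0$. We have
\[
\bbE d^{-n}=\int\Bigl(\frac{x}{x-z}\Bigr)^n\rho(x)\,\dd x .
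\]
Choose an interval that contains $I$ in its interior and near which $\rho$ is analytic. Deform this part of the contour into the lower half-plane, keeping its endpoints fixed. The distance from $z$ to the new contour is bounded below, so $\abs{\bbE d^{-n}}\leq C^{n+1}\leq C^{2n}$. Finally,
\[
\Im\bbE d^{-1}=\int\frac{x\Im z}{\abs{x-z}^2}\rho(x)\,\dd x ,
\]
and the contribution of $\abs{x-\Re z}\leq\Im z$ is bounded below if $\eta_0$ is small.
\end{proof}

Suppose that $\phi$ satisfies the hypotheses of Theorem~\ref{thm:crit} for this $K$, and that $\varphi=1+\phi\geq1/2$. These hypotheses do not involve $z$. By \eqref{eq:red}, for every $n\in\bbZ$,
\[
\sup_{0<\eta\leq\eta_0}\bbE\int_I\abs{\jap{(\calQ_\varkappa-E-\ii\eta)^{-1}\delta_n,\delta_n}}^2\dd E<\infty .
\]
By Fatou's lemma and Proposition~\ref{prp:A1}, almost surely the spectral measures of all the $\delta_n$ are a.c.\ in the interior of $I$. So the spectrum of $\calQ_\varkappa$, and hence that of $\calP_\varkappa$, is purely a.c.\ there.

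For continuous $\varphi$, \cite[Theorem~2.1]{PP} states that almost surely
\begin{equation}
\sigma(\calP_\varkappa)=\{xy:\ x\in\supp\bbP_0,\ y\in\varphi(\bbT)\}.
\label{eq:spec}
\end{equation}
Since $\varphi$ has mean one, it takes the value $1$, and so $I\subset\sigma(\calP_\varkappa)$. It remains to check the hypotheses of Theorem~\ref{thm:crit}.

\subsection{Proof of Theorem~\ref{thm:main}(ii)}\label{sec:ac2}
Put $\alpha_2=\min\{1/24,c_1/6\}$ and let $\alpha\leq\alpha_2$. The function $\alpha\Phi_M$ has the form \eqref{eq:phi} with $T_j=\alpha j^{-6/5}$. Thus $\sum T_j\leq c_1$ and $1+\alpha\Phi_M\geq1/2$. With absolute constants,
\[
\eps_j=\alpha j^{-6/5}M_j^{-1/2},\qquad v_j=\alpha^2j^{-12/5},\qquad s_j\asymp\alpha^2(j+1)^{-7/5}.
\]
In particular $v_j\leq8v_{j+1}$. Take $j_0=0$. We have
\[
M_j\eps_j^4s_j^{-2}\leq CM_j^{-1}j^{-2},\qquad 1+\eps_j/s_j\leq C\alpha^{-1}j^{1/5}.
\]
So the left-hand side of \eqref{eq:crit1} is at most
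\[
C\alpha^{-4}\sum_{j\geq1}M_j^{-1}j^{-6/5}\leq C\alpha^{-4}M^{-1/5},
\]
while the right-hand side is at least $c_1\alpha^2$. Since $j\leq l$ for $l\in B_j$, the left-hand side of \eqref{eq:crit2} is at most
\[
C\alpha^{-4}\sum_{l\geq1}l^3M^{-3^{l-2}}\leq C\alpha^{-4}M^{-1/3}.
\]
Both conditions therefore hold for all $\alpha\in[\alpha_1,\alpha_2]$ once $M\geq C(K)\alpha_1^{-30}$. \qed

\subsection{Proof of Theorem~\ref{thm:lp}}
We may assume that $1<p<2$. Fix $\beta\in(1/p,1)$ and define $\phi$ by \eqref{eq:phi} with
\[
N=2,\qquad M_j=2^j,\qquad a_j=2^{-j/p},\qquad T_j=2^{-j(\beta-1/p)}.
\]
The $p$-th powers of the moduli of the Fourier coefficients of the $j$-th product add up to $(1+2(a_j/2)^p)^{M_j}\leq\ee$. Since $\sum T_j<\infty$, we get $\widehat\phi\in\ell^p$.

Let $\alpha>0$ be so small that $\alpha\sum T_j\leq\min\{1/4,c_1\}$. For the function $\alpha\phi$ we have
\[
\eps_j=\alpha2^{-j\beta},\qquad v_j=\alpha^22^{-j(2\beta-1)},\qquad s_j\asymp v_j .
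\]
Here $0<2\beta-1<1$, so $v_j\leq2v_{j+1}$. Also $\eps_j/s_j\to0$. Hence the left-hand side of \eqref{eq:crit1} is $O(2^{-j_0})=o(s_{j_0})$ as $j_0\to\infty$. The series in \eqref{eq:crit2} converges. So both conditions hold for large $j_0$, depending on $\alpha$. \qed

\section{Localisation: proofs of Theorems~\ref{thm:main}(i), \ref{thm:co} and \ref{thm:And}}\label{sec:pp}

\subsection{A local fractional moment bound}
The following is a variant of \cite{AM} and \cite[Theorem~2.9]{PP}. We include the proof because we need exponents close to $1$, and constants that depend on the density only near the energies considered.

\begin{proposition}\label{prp:loc}
Let $0<p<1$, and let $J$ and $J_0$ be compact intervals in $(0,\infty)$. Suppose that $\bbP_0$ has a density which is supported in $J_0$ and bounded by $\rho_1$ within distance $1/4$ of $J$. There is $c_2>0$, depending only on $p$, $J$, $J_0$ and $\rho_1$, such that the following holds. If $\varphi=1+\phi\geq1/2$ and $\sum_n\abs{\widehat\phi_n}^p\leq c_2/2$, then almost surely the spectrum of $\calP_\varkappa$ in $J$ is pure point.
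\end{proposition}

\begin{proof}
In this proof, constants depend on $p$, $J$, $J_0$ and $\rho_1$. Let $z=E+\ii\eta$ with $E\in J$ and $0<\eta\leq1$. The function $d(x)=1-z/x$ is bounded on $J_0$, and there it satisfies
\[
\abs{d(x)-d(x')}\geq c\abs{x-x'},\qquad \abs{d(x)}\geq c\abs{x-E}.
\]
Write $d=d(\varkappa_0)$. For $\eps\leq1/4$, let $A$ be the event $\abs{\varkappa_0-E}\leq\eps$. For any $\sigma\in\bbC$, the probability that $A$ occurs and $\abs{d-\sigma}\leq t$ is at most $C\min\{\eps,t\}$. Using also the boundedness of $d$, we get
\[
\bbE\{1_A\abs{d-\sigma}^{-p}\}\leq C\eps^{1-p}(1+\abs{\sigma})^{-p},\qquad
\bbE\abs{d-\sigma}^{-p}\geq c(1+\abs{\sigma})^{-p}.
\]
For a small fixed $\eps$, at least half of the last expectation thus comes from the complement of $A$, where $\abs{d}\geq c\eps$. So there is $c_2>0$ such that
\begin{equation}
c_2\,\bbE\abs{d-\sigma}^{-p}\leq\bbE\{\abs{d}^p\abs{d-\sigma}^{-p}\},\qquad\sigma\in\bbC .
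\label{eq:dec}
\end{equation}

Let $u=(D+L_\phi)^{-1}\delta_0$, with $D$ as in \eqref{eq:red}. Then
\[
d_nu(n)=\delta_0(n)-\sum_m\widehat\phi_{n-m}u(m).
\]
By the Schur complement formula, $u(n)=\tau/(d_n-\sigma)$, where $\tau$ and $\sigma$ do not depend on $\varkappa_n$. By \eqref{eq:dec}, the bounded sequence $f(n)=\bbE\abs{u(n)}^p$ satisfies
\[
c_2f\leq\delta_0+\abs{\widehat\phi}^p*f .
\]
Iterating, we find $\bbE\norm{u}^p\leq\sum_nf(n)\leq2/c_2$.

Since $(\calP_\varkappa-z)L_{\sqrt\varphi}=L_{\sqrt\varphi}\varkappa(D+L_\phi)$, we have $(\calP_\varkappa-z)^{-1}\psi_0=\varkappa_0^{-1}L_{\sqrt\varphi}u$. By monotone convergence and Fubini's theorem, almost surely
\[
\sup_{\eta>0}\norm{(\calP_\varkappa-E-\ii\eta)^{-1}\psi_0}<\infty\quad\text{for a.e.\ }E\in J .
\]
Apply Proposition~\ref{prp:A2} to the coefficient $\varkappa_0$, whose distribution is absolutely continuous. It shows that almost surely the spectral measure of $\psi_0$ is pure point in $J$. By stationarity the same holds for every $\psi_n$, and these vectors span the space.
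\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}
Fix $p\in(5/6,1)$. For $\alpha\leq1/24$, formula \eqref{eq:spec} places the spectrum in a fixed compact interval $J\subset(0,\infty)$. The Fourier coefficients of $\Phi_M$ lie in $\ell^p$, so Proposition~\ref{prp:loc} applies to $\alpha\Phi_M$ for all small $\alpha$. \qed

\subsection{Proof of Theorem~\ref{thm:co}}
Let $w\leq1/4$ and $z=1+w\tau$, where $1/3\leq\Re\tau\leq2/3$ and $0<\Im\tau\leq1/3$. Put $d=(1-z/\varkappa_0)/w$. Writing $\varkappa_0=1+wy$, we have
\[
d^{-1}=\frac{1+wy}{y-\tau}.
\]
The density of $y$ equals $(1+w)/2$ on $[0,1]$ and $w/2$ on $(1,1/w]$. Deform $[0,1]$ into the lower semicircle with the same endpoints. On the new contour $\abs{y-\tau}\geq1/3$ and $\abs{1+wy}\leq2$, so $\abs{\bbE d^{-n}}\leq3\cdot6^n$. Also
\[
\Im\bbE d^{-1}\geq\frac12\int_0^1\frac{\Im\tau}{\abs{y-\tau}^2}\,\dd y\geq\frac\pi4 .
\]
Thus Assumption~\ref{ass:D} holds with $K=18$, for all $w\leq1/4$.

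Fix $\alpha$ and $M$ as in Section~\ref{sec:ac2}, so that Theorem~\ref{thm:crit} applies to $\alpha\Phi_M$ with this $K$. With the present $D$, we have $L_\varphi-z/\varkappa=w(D+L_{\alpha\Phi_M})$. The argument of Section~\ref{sec:ac1} now gives purely a.c.\ spectrum in $(1+w/3,1+2w/3)$.

By \eqref{eq:spec}, the spectrum is an interval containing $[1,2]$ and contained in $[1/2,3]$. Within distance $1/4$ of $J=[3/2,3]$, the density of $\bbP_0$ is at most $1/2$. So the constant $c_2$ in Proposition~\ref{prp:loc}, taken with $p=9/10$, does not depend on $w$. That proposition therefore applies to $w\alpha\Phi_M$ for all small $w$. \qed

\subsection{Proof of Theorem~\ref{thm:And}}
Take $D=V-z$, so that $(D+L_\phi)^{-1}$ is the resolvent of $V+L_\phi$. The proof of Lemma~\ref{lma:ver} applies with $1/(x-z)$ in place of $x/(x-z)$. Section~\ref{sec:ac} then gives purely a.c.\ spectrum in $I$.

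As in \eqref{eq:mu}, we have $\bbE\Im\jap{(D+L_\phi)^{-1}\delta_0,\delta_0}\geq1/(2K)$ for $\Re z\in I$ and all small $\Im z>0$. Outside the almost sure spectrum this expectation would tend to zero with $\Im z$. Hence $I$ is contained in the spectrum.

Localisation at small $\alpha$ follows from the proof of Proposition~\ref{prp:loc}, with $d(x)=x-z$ and with $\delta_n$ in place of $\psi_n$. \qed

\appendix
\section{Two spectral criteria}

Let $A$ be a bounded self-adjoint operator, $\psi$ a vector and $J$ a bounded interval.

\begin{proposition}[{\cite[Theorem~4.1]{Klein}}]\label{prp:A1}
If
\[
\liminf_{\eta\to0_+}\int_J\abs{\jap{(A-E-\ii\eta)^{-1}\psi,\psi}}^2\dd E<\infty,
\]
then the spectral measure of $\psi$ is absolutely continuous in the interior of $J$.
\end{proposition}

Indeed, the Poisson integrals of the spectral measure converge to it weakly, and along a subsequence they are bounded in $L^2(J)$.

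\begin{proposition}[\cite{SW}]\label{prp:A2}
Suppose that $\sup_{\eta>0}\norm{(A-E-\ii\eta)^{-1}\psi}<\infty$ for Lebesgue almost every $E\in J$. Then for Lebesgue almost every real $t$, the spectral measure of $\psi$ for the operator $A+t\jap{\cdot,\psi}\psi$ is pure point in $J$.
\end{proposition}

\end{document}
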